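# Higher Euler inequalities for crossing numbers, and the size of bipartite k-planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Euler's bounds cr ≥ m − 3n + 6 and, for bipartite graphs, cr ≥ m − 2n + 4 to infinite families of sharp inequalities. They double the best known asymptotic constant in the Crossing Lemma, bringing it within a factor 1.22 of optimal. For bipartite graphs they give a constant within a factor 9/8 of optimal. We also determine, for every k, the exact maximum size of a sufficiently unbalanced bipartite k-planar graph. Huang, Ouyang and Dong proved the case k = 1 and asked about k = 2.

## 1. Introduction

Graphs are finite and simple, with $n$ vertices and $m$ edges. A bipartite graph has parts $X,Y$ of sizes $x,y$. In a drawing, edges are simple arcs with no vertex in their interiors. They meet in finitely many interior points, each a transversal crossing of exactly two edges. The crossing number is denoted $\operatorname{cr}(G)$. A graph is *$k$-planar* if it has a drawing with at most $k$ crossings on each edge.

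### Previous results

The literature is cited from memory. None of the proofs below depends on it.

The Crossing Lemma of Ajtai–Chvátal–Newborn–Szemerédi and Leighton states that $\operatorname{cr}(G)\ge c\,m^3/n^2$ when $m/n$ is large enough. Improving $c$ is a principal motivation for bounding the size of $k$-planar graphs, and progress has come from analysing small values of $k$.

| Authors | $c$ |
|---|---|
| Pach–Tóth (1997) | 1/33.75 |
| Pach–Radoičić–Tardos–Tóth (2006) | 1/31.1 |
| Ackerman (2019) | 1/29 |
| Büngener–Kaufmann (2024) | 1/27.48 |
| Büngener–Franz–Kaufmann–Pfister (2025) | about 1/27.2 |

The resulting bound for $k$-planar graphs is about $3.7\sqrt k\,n$ edges. A construction of Pach and Tóth shows that $c\le 8/(9\pi^2)\approx1/11.1$.

For bipartite $k$-planar graphs, the maximum size is known up to an additive constant for $k\le3$:

- $3n$ for $k=1$ (Karpov);
- $3.5n$ for $k=2$ (Angelini–Bekos–Kaufmann–Pfister–Ueckerdt);
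- $4n$ for $k=3$ (Büngener–Pfister), which gives $c\approx1/16.5$ for bipartite graphs.

For prescribed part sizes, Huang, Ouyang and Dong (*On the sizes of bipartite 1-planar graphs*) proved $m\le 2n+4x-12$ when $k=1$. This had been conjectured by Czap, Przybyło and Škrabuľáková. Problem 4 of Huang, Ouyang and Dong asks for the analogue when $k=2$.

### New results

**Theorem 1.**

(a) *For every graph $G$ and every integer $d$ with $3\le d\le n$,*
$$\operatorname{cr}(G)\ \ge\ \binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right).$$

(b) *For every bipartite graph $G$ and all integers $2\le p\le x$ and $2\le q\le y$,*
$$\operatorname{cr}(G)\ \ge\ (p-1)(q-1)\,(m-py-qx+pq).$$

The cases $d=3$ and $p=q=2$ are Euler's bounds.

**Theorem 2.**

(a) *If $m\ge3n$, then*
$$\operatorname{cr}(G)\ge\frac{m(m-3n)(2m-3n)}{27n^2}.$$

(b) *If $G$ is bipartite and $m\ge 2n$, then*
$$\operatorname{cr}(G)\ge \frac{(m-2n)^3}{27xy}.$$
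*Here $27$ cannot be replaced by any number smaller than $24$.*

(c) *Every $k$-planar graph satisfies $m\le\frac34\big(3+\sqrt{12k+1}\big)n$. Every bipartite $k$-planar graph satisfies $m\le\sqrt{27kxy/2}+3n$.*

Part (a) beats every constant in the table once $m\ge8n$, and its constant tends to $1/13.5$ as $m/n\to\infty$. Part (b) improves the asymptotic bipartite constant from $1/16.5$ to $1/6.75$. Part (c) lowers the coefficient of $\sqrt k\,n$ from $3.7$ to $2.6$.

**Theorem 3.** *For all $k\ge0$ and $x\ge2$, every bipartite $k$-planar graph satisfies*
$$m\le 2y+(4k+2)(x-2)=2n+4kx-8k-4 .$$
*Equality is attained whenever $y\ge(4k+2)(x-2)$.*

For $k=1$ this is the theorem of Huang, Ouyang and Dong. For $k=2$ it answers their problem with the sharp bound $2n+8x-20$.

### Credit and scope

Applied to $K_n$ and $K_{x,y}$, Theorem 1 gives the Harary–Hill and Zarankiewicz formulas (Section 4). I have an uncertain recollection of 2026 announcements, attributed to OpenAI, proving those two formulas by signed intersections and polynomial interpolation. That recollection prompted the approach to Theorem 1, and I claim no priority for those two cases. What I claim as new is the inequality for arbitrary graphs, together with Theorems 2 and 3.

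Other ideas I drew on are these:

- Lemma 4 belongs to the van Kampen–Tutte theory of signed crossings.
- The basis in Lemma 5 was suggested by weakly separated set systems (Leclerc–Zelevinsky, Galashin).
- The spaces $\Sigma$ in Section 3 are stress spaces from Kalai's hyperconnectivity and from the bipartite rigidity of Kalai, Nevo and Novik.
- Combining derivatives in generic parameters with anisotropy is in the spirit of Papadakis and Petrotou.
- The area count in Section 5 is inspired by Przytycki's *Arcs intersecting at most once*.

## 2. Three lemmas

Write $uv$ for an edge directed from $u$ to $v$. A function $\phi$ on directed edges is *antisymmetric* if $\phi(vu)=-\phi(uv)$. It is a *flow* if, in addition, $\sum_{u\in N(w)}\phi(wu)=0$ for every vertex $w$.

Fix a drawing of $G$ with $\operatorname{cr}(G)$ crossings. As is standard, in such a drawing adjacent edges do not cross and no two edges cross twice. Give each edge a reference direction. Let $C$ be the set of **ordered** pairs of crossing edges, so that
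$$|C|=2\operatorname{cr}(G).$$
For $(e,f)\in C$, let $\varepsilon(e,f)=\pm1$ be the sign of the determinant of their directions at the crossing.

At each vertex $w$, list the neighbours in the counterclockwise order of their edges, starting anywhere. Put $s_w(u,v)=1$ if $u$ precedes $v$, $s_w(u,v)=-1$ if $v$ precedes $u$, and $s_w(u,u)=0$.

**Lemma 4.** *Let $\Phi(e,f)$ take values in a field of characteristic zero and be a flow in each argument when the other is fixed. Then*
$$\sum_{(e,f)\in C}\varepsilon(e,f)\Phi(e,f)+\frac12\sum_w\sum_{u,v\in N(w)}s_w(u,v)\Phi(wu,wv)=0.\tag{1}$$

*Proof.* A matrix whose rows and columns lie in a subspace $Z$ belongs to $Z\otimes Z$. The flow space is spanned by integer flows. So we may assume $\Phi(e,f)=\phi(e)\psi(f)$ for integer flows $\phi,\psi$.

Take a small disc around each vertex. Outside the discs, replace each edge by two close parallel copies, the second to the left of the first. On the boundary of each disc, just before the first edge, place two points $o_1,o_2$ in counterclockwise order. Join $o_i$ by chords to the ends of all the $i$-th copies at that disc.

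Weight the first copy of $G$ by $\phi$ and the second by $\psi$. These are two 1-cycles in the plane, so their signed intersection number is zero.

The intersections outside the discs give the first sum in (1). In the disc at $w$, a chord from $o_1$ crosses a chord from $o_2$ exactly when its other end comes earlier. With both chords directed away from $o_1,o_2$, the sign is positive. So this disc contributes
$$\sum_{u\text{ before }v}\phi(wu)\psi(wv),$$
together with $\phi(e)\psi(e)$ for each edge $e$ whose tail is $w$.

Summed over all discs, these extra terms equal $\frac12\sum_w\sum_u\phi(wu)\psi(wu)$. Now subtract $\frac12\sum_{u,v}\phi(wu)\psi(wv)=0$ at each $w$. This gives the second sum in (1). ∎

The next lemma is the key to handling vertices of arbitrary degree.

**Lemma 5.** *Let $t_1<\dots<t_D$ be real and let $r\ge0$. Let $\alpha_1,\dots,\alpha_D$ be real polynomials of degree at most $r$, not all zero, such that*
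$$\sum_j t_j^h\alpha_j=0\qquad(0\le h\le r+1).\tag{2}$$
*Then*
$$\sum_{i,j}|t_i-t_j|\,\alpha_i(t_j)\,\alpha_j(t_i)<0 .$$

*Proof.* Call $a\in\mathbb R^D$ *balanced* if $\sum a_i=\sum a_it_i=0$. Put $E(a,b)=\sum_{i,j}|t_i-t_j|a_ib_j$. For balanced $a$ we have two facts.

(i) If $a\neq0$, then $E(a,a)=-2\int\big(\sum_{t_i<\xi}a_i\big)^2d\xi<0$.

(ii) If $a$ is supported in an interval of indices $[g,h]$ and $b$ vanishes on $(g,h)$, then $E(a,b)=0$. Indeed, for $j\notin(g,h)$, the quantity $|t_i-t_j|$ is an affine function of $t_i$ for $i\in[g,h]$.

Let $W$ be the space of tuples of polynomials of degree at most $r$ satisfying (2). By Vandermonde, $W=0$ if $D\le r+2$, and otherwise $\dim W=(r+1)(D-r-2)$. We exhibit an orthogonal basis for the symmetric form
$$\langle\alpha,\beta\rangle=\sum_{i,j}|t_i-t_j|\alpha_i(t_j)\beta_j(t_i).$$

Consider the triples of indices $c<g<h\le D$ with $1\le c\le r+1$ and $h-g=r+2-c$. There are $(r+1)(D-r-2)$ of them. For each, put
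$$T=[1,c]\cup[g,h],\qquad I=T\setminus\{c,g,h\},$$
so that $|T|=r+3$ and $|I|=r$. Define
$$P(z)=\prod_{i\in I}(z-t_i),\qquad \sigma_j=\prod_{i\in T\setminus\{j\}}(t_j-t_i)^{-1}\quad(j\in T),$$
and $\sigma_j=0$ for $j\notin T$. By Lagrange interpolation, $\sum_j\sigma_jF(t_j)=0$ whenever $\deg F\le r+1$. Hence $(\sigma_jP)_j\in W$.

Take a second triple and mark its data with tildes. The pairing of the two elements of $W$ is $E(a,b)$, where
$$a_j=\sigma_j\tilde P(t_j),\qquad b_j=\tilde\sigma_jP(t_j).$$
These vectors are balanced, and their supports are $T\setminus\tilde I$ and $\tilde T\setminus I$. Up to symmetry there are three cases.

- If the triples coincide, then $a=b\ne0$, and the pairing is negative by (i).
- If $c<\tilde c$, then $a$ is supported in $[g,h]$ and $b$ vanishes on $(g,h)$. The pairing is zero by (ii).
- If $c=\tilde c$ and $g<\tilde g$, then $h<\tilde h$. So $a$ is supported in $[c,\tilde g]$ and $b$ vanishes on $(c,\tilde g)$. The pairing is again zero.

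We have found $\dim W$ mutually orthogonal vectors with negative squares, so the form is negative definite. ∎

**Lemma 6.** *Let $F_u$ be finitely many polynomials in $z$ of degree less than $N$ over a commutative ring, and let $t_u$ be elements of that ring. If $\sum_ut_u^h(t_u-z)F_u=0$ for $0\le h<N$, then $\sum_ut_u^hF_u=0$ for $0\le h<N$.*

*Proof.* Put $\mu_h=\sum_ut_u^hF_u$. The hypothesis says $\mu_{h+1}=z\mu_h$, so $\mu_N=z^N\mu_0$. Since $\deg\mu_N<N$, we get $\mu_0=0$, and the rest follow. ∎

## 3. Proof of Theorem 1

We construct a vector space $U$ whose dimension is at least the claimed bound. We then embed it as a totally isotropic subspace of a nondegenerate space of dimension $2\operatorname{cr}(G)$. Both parts of the theorem are proved together.

Assign an indeterminate $t_v$ to each vertex, and let $K=\mathbb Q(t_v:v\in V(G))$. Define integers $d_w$, a space $\mathcal P\subset K[z_1,z_2]$ and a polynomial $R$ as follows.

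**Case (a).** Put $d_w=d$ for every vertex $w$. Let $\mathcal P$ consist of the symmetric polynomials of degree at most $d-3$ in each variable, so $\dim\mathcal P=\binom{d-1}2$. Put
$$R(s,z)=(s_1-z_1)(s_1-z_2)(s_2-z_1)(s_2-z_2).$$

**Case (b).** Put $d_w=q$ for $w\in X$ and $d_w=p$ for $w\in Y$. Let $\mathcal P$ consist of the polynomials of degree at most $p-2$ in $z_1$ and at most $q-2$ in $z_2$, so $\dim \mathcal P=(p-1)(q-1)$. Put
$$R(s,z)=(s_1-z_1)(s_2-z_2).$$

For an edge $e$ with ends $u,v$, write $t_e=(t_u,t_v)$. In case (b) the end in $X$ is always written first, whatever the direction of $e$. In case (a) the order is immaterial. In both cases, $R(t_e,t_f)=0$ exactly when $e$ and $f$ share an end.

Let $U$ be the $K$-space of antisymmetric functions $e\mapsto A_e\in\mathcal P$ such that
$$\sum_{u\in N(w)}t_u^hA_{wu}=0\qquad(w\in V(G),\ 0\le h<d_w).\tag{3}$$

### Step 1. The dimension of U

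We have $U=\Sigma\otimes\mathcal P$, where $\Sigma$ is the space of antisymmetric $K$-valued functions $\sigma$ whose moments
$$\mu_{w,h}=\sum_{u\in N(w)} t_u^h\sigma(wu)\qquad(0\le h<d_w)$$
all vanish. We bound the rank of the linear map $\sigma\mapsto\mu$, whose domain has dimension $m$.

In case (a), for any antisymmetric $\sigma$, the matrix $\big(\sum_wt_w^g\mu_{w,h}\big)_{0\le g,h<d}$ is antisymmetric. As $n\ge d$, Vandermonde shows that unrestricted arrays $\mu$ produce all $d\times d$ matrices. So antisymmetry imposes $\binom{d+1}2$ independent conditions on $\mu$, and the rank is at most $dn-\binom{d+1}2$.

In case (b),
$$\sum_{u\in X}t_u^g\mu_{u,h}+\sum_{v\in Y}t_v^h\mu_{v,g}=0\qquad(0\le g<p,\ 0\le h<q).$$
These $pq$ conditions are independent by Vandermonde, as $x\ge p$. So the rank is at most $qx+py-pq$.

In both cases, $\dim U$ is at least the right-hand side in Theorem 1. It remains to prove that $\dim U\le\operatorname{cr}(G)$.

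### Step 2. An identity in two sets of variables

Take a second set of indeterminates $t'_v$. For $B\in U$, let $B'$ be obtained by replacing $t$ with $t'$ in all coefficients. For $A,B\in U$, define
$$\Phi(e,f)=R(t_e,t'_f)\,A_e(t'_f)\,B'_f(t_e).\tag{4}$$
This is antisymmetric in each directed edge.

Fix $f$ and a vertex $w$. As $u$ ranges over $N(w)$, the product $R(t_{wu},t'_f)B'_f(t_{wu})$ is the value at $t_u$ of a single polynomial of degree less than $d_w$. Hence (3) gives $\sum_u\Phi(wu,f)=0$. The same argument, using (3) for $B'$, applies to the second edge. So $\Phi$ satisfies (1).

Every denominator in this identity is a nonzero polynomial in $t$ times a nonzero polynomial in $t'$. We may therefore substitute $t'=t$, either directly or after differentiating.

### Step 3. Isotropy

Substitute $t'=t$ in (1). The vertex terms vanish because of the factor $R$, which leaves
$$\sum_{(e,f)\in C}\varepsilon(e,f)R(t_e,t_f)\,A_e(t_f)\,B_f(t_e)=0 .\tag{5}$$
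Define
$$\operatorname{ev}:U\to K^C,\qquad \operatorname{ev}(A)(e,f)=A_e(t_f).$$
The bilinear form
$$(a,b)\longmapsto\sum_{(e,f)\in C}\varepsilon(e,f)R(t_e,t_f)\,a(e,f)\,b(f,e)$$
on $K^C$ is nondegenerate, because crossing edges share no end. By (5), it vanishes identically on $\operatorname{ev}(U)$. Therefore
$$\dim\operatorname{ev}(U)\le |C|/2=\operatorname{cr}(G).$$
The last two steps show that $\operatorname{ev}$ is injective.

### Step 4. Elements of the kernel are divisible by R

Let $\operatorname{ev}(A)=0$ and take $B=A$ in (4). Fix a vertex $w$, apply $\partial/\partial t'_w$ to (1), and then set $t'=t$.

For $(e,f)\in C$, both $A_e(t'_f)$ and $A'_f(t_e)$ vanish at $t'=t$. By the product rule, the crossing terms contribute nothing.

Each term belonging to a vertex $a$ contains the factor $t_a-t'_a$, since
$$R(t_{au},t'_{av})=\begin{cases}(t_a-t'_a)(t_u-t'_v)(t_a-t'_v)(t_u-t'_a)&\text{in case (a)},\\ (t_a-t'_a)(t_u-t'_v)&\text{in case (b)}.\end{cases}$$
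So only the terms with $a=w$ survive. They give
$$\sum_{u,v\in N(w)}s_w(u,v)(t_v-t_u)\,\alpha_u(t_v)\,\alpha_v(t_u)=0,\tag{6}$$
where $\alpha_u$, together with a degree bound $r$, is given by the following table.

| Case | $\alpha_u(z)$ | $r$ |
|---|---|---|
| (a) | $(t_u-t_w)A_{wu}(t_w,z)$ | $d-3$ |
| (b), $w\in X$ | $A_{wu}(t_w,z)$ | $q-2$ |
| (b), $w\in Y$ | $A_{wu}(z,t_w)$ | $p-2$ |

In every row $\deg\alpha_u\le r$, and (3) gives $\sum_ut_u^h\alpha_u=0$ for $0\le h\le r+1$.

Embed $K$ in $\mathbb R$ by sending the indeterminates to algebraically independent reals that increase along the chosen order of $N(w)$. Then $s_w(u,v)(t_v-t_u)$ becomes $|t_u-t_v|$. By Lemma 5 and (6), every $\alpha_u$ is zero. The embedding depends on $w$, but it is injective, so the conclusion $\alpha_u=0$ holds over $K$.

This applies at every vertex. Let $e$ have ends $u,v$.

- In case (a), $A_e$ is divisible by $t_u-z_1$ and $t_v-z_1$. By symmetry it is also divisible by $t_u-z_2$ and $t_v-z_2$.
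- In case (b), with $u\in X$, it is divisible by $t_u-z_1$ and $t_v-z_2$.

In both cases,
$$A_e(z)=R(t_e,z)\,\hat A_e(z)$$
for an antisymmetric function $e\mapsto\hat A_e\in\mathcal P$.

### Step 5. Descent

Suppose the kernel is nonzero. Choose a nonzero $A$ in it that minimises the largest total degree of the polynomials $A_e$.

Substitute the factorisation from Step 4 into (3) at a vertex $w$, and cancel the common factors of the form $t_w-z_i$. In case (a), the remaining factors of $R$ are $t_u-z_1$ and $t_u-z_2$. In case (b), just one of these remains. Lemma 6, with $N=d_w$, removes them one at a time. Hence $\hat A$ satisfies (3), so $\hat A\in U$.

Since $R(t_e,t_f)\neq0$ on $C$, we also have $\operatorname{ev}(\hat A)=0$. But $\hat A$ is nonzero and has smaller degree than $A$, a contradiction.

Thus $\operatorname{ev}$ is injective and $\dim U\le\operatorname{cr}(G)$. ∎

## 4. Consequences and sharpness

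### Proof of Theorem 2

**(a)** Put $\rho=m/n\ge3$. Choose an integer $d\ge3$ with
$$\tfrac32(d-1)\le\rho\le\tfrac32d.$$
Since $\rho\le(n-1)/2$, we have $d\le n$. Theorem 1(a) gives $\operatorname{cr}(G)/n\ge\binom{d-1}2(\rho-d)$.

At both ends of the displayed interval, this linear function of $\rho$ agrees with
$$g(\rho)=\rho(\rho-3)(2\rho-3)/27.$$
The common values are $(d-1)(d-2)(d-3)/4$ and $d(d-1)(d-2)/4$. As $g$ is convex for $\rho\ge3/2$, it lies below the linear function on the interval. This proves (a).

**(b)** We may assume $M=m-2n>0$. Put
$$p=2+\left\lfloor \frac{M}{3y}\right\rfloor,\qquad q=2+\left\lfloor \frac{M}{3x}\right\rfloor .$$
Then $m-py-qx\ge M/3>0$. Since $m\le xy$, this also shows $p\le x$ and $q\le y$. Theorem 1(b) gives
$$\operatorname{cr}(G)\ge\frac M{3y}\cdot\frac M{3x}\cdot\frac M3 .$$

For the last assertion, fix $w\ge3$ and take the vertex set $\{1,\dots,N\}^2$ with $N$ even. Join $(i,j)$ to $(i+a,j+1)$ by a segment for $0\le a<w$, whenever both points exist. Perturb to remove multiple crossing points. This graph is bipartite, with $x=y=n/2$ and $m=(w-o(1))n$ as $N\to\infty$.

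An edge with offset $a$ crosses at most $|a-a'|-1$ edges with offset $a'\ne a$, and none with offset $a$. So the number of crossings is at most
$$n\sum_{a<a'}(a'-a-1)=n\binom w3 .$$
The ratio of this to $(m-2n)^3/(xy)$ tends to $\binom w3/\big(4(w-2)^3\big)$, which tends to $1/24$ as $w\to\infty$.

**(c)** We may assume $m\ge3n$. A $k$-planar graph has $\operatorname{cr}(G)\le km/2$. By (a), $(\rho-3)(2\rho-3)\le27k/2$, and solving for $\rho$ gives the first bound. The second follows from (b), because
$$(m-2n)^3-m(m-3n)^2=n^2(3m-8n)\ge0. \qquad ∎$$

### Cases of equality in Theorem 1

**Complete graphs.** For $K_n$ with $n\ge5$, take $d=\lceil n/2\rceil$. The bound is
$$\binom{d-1}2\binom{n-d}2=\frac14\Big\lfloor\frac n2\Big\rfloor\Big\lfloor\frac{n-1}2\Big\rfloor\Big\lfloor\frac{n-2}2\Big\rfloor\Big\lfloor\frac{n-3}2\Big\rfloor,$$
which is the number of crossings in Hill's classical drawing.

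**Complete bipartite graphs.** For $K_{x,y}$ with $x,y\ge3$, take $p=\lceil x/2\rceil$ and $q=\lceil y/2\rceil$. The bound is
$$\Big\lfloor\frac x2\Big\rfloor\Big\lfloor\frac{x-1}2\Big\rfloor\Big\lfloor\frac y2\Big\rfloor\Big\lfloor\frac{y-1}2\Big\rfloor,$$
which is the number of crossings in Zarankiewicz's drawing. These two families show that every inequality in Theorem 1 is attained.

**$K_{2s}$ minus a perfect matching.** For $s\ge3$, taking $d=s$ gives $\operatorname{cr}\ge6\binom s4$. Mohar's antipodal drawing attains this. Place $s$ antipodal pairs generically on the sphere and join non-antipodal points by shortest arcs. The four edges between two pairs form a great circle. Two such circles cross twice if they use four different pairs, and otherwise meet only at vertices. Hence the crossing number is exactly $6\binom s4$, the value Mohar conjectured.

## 5. Proof of Theorem 3

The case $x=2$ is immediate, with equality for $K_{2,y}$. Assume $x\ge3$. In this section, adjacent edges may cross and two edges may cross several times.

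### The upper bound

Deleting a vertex of $Y$ of degree at most two does not decrease $m-2y$. So assume that all degrees in $Y$ are at least three.

Take a $k$-planar drawing on the sphere and remove the points of $X$. We use the following standard facts of hyperbolic geometry.

- The punctured sphere has a complete hyperbolic metric of area $2\pi(x-2)$, with a cusp at each puncture. Its universal cover is the Poincaré disc $\mathbb H$.
- A geodesic ray running into a cusp lifts to rays ending on the boundary circle. Rays into different cusps have different endpoints.
- A convex ideal polygon with $j$ vertices has area $\pi(j-2)$.

After applying a homeomorphism to the drawing, we may assume that near each puncture the edges are disjoint geodesic rays.

Let $v\in Y$, and let $\tilde v\in\mathbb H$ be a lift of $v$. Lifting the edges at $v$ gives a *star* centred at $\tilde v$. It has $\deg v$ distinct endpoints on the circle, because the neighbours of $v$ are distinct. Let $P(\tilde v)$ be the interior of the convex hull of these endpoints. Its area is $\pi(\deg v-2)$. Each lifted edge has at most $k$ crossings.

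**Claim.** *Every point of $\mathbb H$ lies in $P(\tilde v)$ for at most $2k+1$ lifted vertices $\tilde v$.*

Suppose that a point lies in the polygons of $N$ distinct stars, and move it to the centre of the disc by an isometry. The endpoints of each star divide the circle into arcs, which we call its *gaps*. Every gap has length less than $\pi$, since the polygon contains the centre in its interior.

Edges of these $N$ stars that have a common endpoint on the circle are otherwise disjoint near it. Spread their ends slightly apart along the circle, without changing any crossings. All endpoints are now distinct, and all gaps are still shorter than $\pi$.

Choose a longest gap $J$ among all $N$ stars. Let $e,f$ be the two edges of its star that end at the ends of $J$. Every other star has an endpoint inside $J$, since otherwise one of its gaps would strictly contain $J$. It also has an endpoint outside $J$, since otherwise it would have a gap longer than $\pi$. Its path between these two endpoints must therefore cross $e\cup f$.

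Different stars give different crossings, and $e\cup f$ has at most $2k$ crossings. So $N-1\le2k$, which proves the claim.

Now integrate the number of polygons containing a point over a fundamental domain. The deck group acts simply transitively on the lifts of each $v$, so these lifts together contribute $\pi(\deg v-2)$. By the claim,
$$\pi(m-2y)=\sum_{v\in Y}\pi(\deg v-2)\le(2k+1)\cdot2\pi(x-2).$$
This is the required bound.

### The construction

We first draw $K_{3,2k+1}$ inside a triangle $abc$, with the corners as one part and at most $k$ crossings on each edge. For $k=0$, use a single star.

For $k\ge1$, take the triangle to be equilateral. Put $a',b',c'$ halfway from its centre to $a,b,c$ respectively, and join each of them to all three corners by segments. The only crossings are
$$a'b\times b'a,\qquad a'c\times c'a,\qquad b'c\times c'b.$$

Deform the drawing near $a'$ so that the edge to $b$ leaves upwards and the other two leave downwards. Replace $a'$ by $k$ copies on a short horizontal segment, with their edges following the old ones. Each pair of copies creates one crossing, between an edge to $a$ and an edge to $c$. Replace $b'$ by $k$ copies in the same way, with the edge to $a$ leaving upwards.

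The numbers of crossings per edge are now bounded as follows.

| Edges | Crossings on each |
|---|---|
| copies of $a'b$ and $b'a$ | $k$ |
| copies of $a'a$ and $b'b$ | at most $k-1$ |
| copies of $a'c$ and $b'c$ | at most $(k-1)+1$ |
| $c'a$ and $c'b$ | $k$ |
| $c'c$ | $0$ |

Take a triangulation of the sphere with vertex set $X$, and insert this drawing into each of its $2x-4$ faces. This uses $(4k+2)(x-2)$ vertices of $Y$, each of degree three. Give all remaining vertices of $Y$ degree two, drawing them as parallel uncrossed paths along one edge of the triangulation. Finally, erase the edges of the triangulation.

The resulting bipartite graph is $k$-planar and has exactly $2y+(4k+2)(x-2)$ edges. ∎

In this drawing adjacent edges do not cross and no two edges cross twice. So Theorem 3 is also sharp under the stricter drawing convention of Huang, Ouyang and Dong.

## 6. What remains open

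The optimal asymptotic constants are not determined here. The coefficient of $m^3/n^2$ for general graphs now lies in $[2/27,\ 8/(9\pi^2)]$, and the coefficient of $m^3/(xy)$ for bipartite graphs lies in $[1/27,\ 1/24]$. When $x\le y<(4k+2)(x-2)$, Theorems 2(c) and 3 give upper bounds on the size of a bipartite $k$-planar graph but do not determine the maximum.
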